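\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[square]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\A}{\mathbb{A}}\newcommand{\V}{\mathbb{V}}
\newcommand{\GG}{\mathbb{G}}\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cW}{\mathcal{W}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cS}{\mathcal{S}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\bx}{\mathbf{x}}\newcommand{\by}{\mathbf{y}}\newcommand{\mm}{\mathbf{m}}
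\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\red}{red}\DeclareMathOperator{\Nm}{N}

\begin{document}
\title{Non-integral motivic classes on products of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ and $E'$ be elliptic curves over a totally real field, both with split multiplicative reduction at a place $v$. We prove that the motivic cohomology of $h^1(E)\otimes h^1(E')$ contains a class that is non-integral at $v$ and integral at every other place, as the $S$-integral Beilinson conjecture predicts. For geometrically non-isogenous curves over $\Q$, this proves the weak form of that conjecture whenever $S$ contains no prime at which both curves have potentially good reduction. The classes come from Hecke correspondences on Shimura curves, and we detect them using Siegel modular forms of genus two.
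\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
Given a finite place $v$ of a number field, there is an element of the field that is a unit at every place except $v$. The $S$-integral form of Beilinson's conjectures (see \citep{Ram}) predicts a similar statement in motivic cohomology: a pole of an Euler factor should be accounted for by a global class that fails to be integral at that place only.

Consider two elliptic curves $E$ and $E'$ over a number field $F$. Let
\[
\cH=H^3_{\cM}(h^1(E)\otimes h^1(E'),\Q(2))
\]
be the subspace of $CH^2(E\times E',1)_\Q$ on which $[-1]\times1$ and $1\times[-1]$ both act by $-1$. For a finite set $S$ of finite places, let $\cH_S\subset\cH$ consist of the classes that are integral outside $S$. Write $L(s)=\prod_vL_v(s)$ for the $L$-function of $H^1(E)\otimes H^1(E')$. The prediction is then
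\begin{equation}\label{eq:conj}
\dim_\Q \cH_S/\cH_\emptyset=-\sum_{v\in S}\ord_{s=1}L_v(s).
\end{equation}

When $E=E'$ is defined over $\Q$, non-integral classes at the good primes were constructed by \citet{Mil} and \citet{Fla}. For non-isogenous curves over $\Q$, \citet{Bei} used modular units to construct a class whose real regulator gives $L'(1)$. However, \citet{Sch1,Sch2} showed that these classes are integral everywhere, so they say nothing about \eqref{eq:conj}. Over a local field, non-integral classes were obtained from curves of genus two by \citet{Spi} in the case of good reduction and by \citet{Sre} in the case of split multiplicative reduction. They can be defined over number fields, but then have boundaries at other, uncontrolled, primes. The global problem at the multiplicative primes is raised and left open in \citep{Sre}. Our main result solves it.

\begin{theorem}\label{thm:main}
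Let $E$ and $E'$ be elliptic curves over a totally real field $F$.
\begin{enumerate}
\item Let $v$ be a place such that, over $F_v$, the two curves are twists of Tate curves by the same character of order at most two. Then there is a class in $\cH$ that is non-integral at $v$ and integral at all other places.
\item Formula \eqref{eq:conj} holds for every set $S$ of places at which $E\times E'$ does not have potentially good reduction.
\end{enumerate}
\end{theorem}

No modularity hypothesis is needed. For semistable curves, part (2) covers all the places of bad reduction. We do not treat places of potentially good reduction. Over $\Q$, we can combine the theorem with the results of Beilinson and Scholl.

\begin{corollary}\label{cor:Q}
Let $E,E'$ be geometrically non-isogenous elliptic curves over $\Q$, let $S$ be as in Theorem \ref{thm:main}(2), and let $L^S(s)=\prod_{p\notin S}L_p(s)$. Then the weak $S$-integral Beilinson conjecture holds at $s=1$. That is, $\cH_S$ has a subspace of dimension $\ord_{s=1}L^S(s)$ on which the determinant of the $S$-regulator is a non-zero rational multiple of the leading coefficient of $L^S(s)$.
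\end{corollary}

Here the $S$-regulator consists of Beilinson's regulator and the maps $\log p\cdot r_p$ of Section \ref{ss:integrality}. As an example, the elliptic curves of conductors $14$ and $35$ both have split multiplicative reduction at $7$, so that $\dim\cH_{\{7\}}\geq2$ for their product.

Theorem \ref{thm:main} is deduced from a result on Shimura curves. Let $F\neq\Q$ be totally real and let $B$ be a quaternion algebra over $F$ that is split at exactly one real place. Assume that the set $\Sigma$ of finite places where $B$ ramifies is not empty. Let $X_U$ be an associated Shimura curve of neat level, maximal at $\Sigma$. It is totally degenerate at each $w\in\Sigma$. Let $\cC_w^U$ be the space of harmonic cochains on its dual graph at $w$ that are invariant under the centre of $B^\times(\A_f)$ and under the Atkin--Lehner operators at $\Sigma$. Each $\beta_w\in\cC_w^U\otimes\cC_w^U$ defines a linear form $r_{\beta_w}$ on $CH^2(X_U\times X_U,1)$, which factors through the boundary map at $w$ (see Section \ref{ss:reg}). We call a higher Chow cycle on $X_U\times X_U$ \emph{special} if it is defined over $F$ and supported on Hecke correspondences.

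\begin{theorem}\label{thm:shimura}
Let $\beta_w\in\cC_w^U\otimes\cC_w^U$ for $w\in\Sigma$. If $\sum_{w}r_{\beta_w}$ vanishes on all special higher Chow cycles, then $\beta_w=0$ for every $w$. Equivalently, the regulators of special cycles span $\bigoplus_{w\in\Sigma}(\cC_w^U\otimes\cC_w^U)^\vee$.
\end{theorem}

The proof is indirect. If $\sum r_{\beta_w}$ vanishes on special cycles, then the $\beta_w$ give rise to an intersection pairing on special divisors of an integral model. We show that its values are the Fourier coefficients $a(T)$ of a holomorphic form of weight two on $Sp_4$. When $T$ is isotropic at $v\in\Sigma$, the corresponding intersection lies in the fibre at $v$ and can be computed. If $\beta_v\neq0$, we find a $T$ for which $a(\varpi_v^{2k}T)$ is a non-zero multiple of $k$. This requires a Jordan block in a Jacquet module, and holomorphic forms of weight two do not have one.

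Several ingredients have close precedents. Higher Chow cycles on special divisors are related to the dual pair $(Sp_4,O(V))$, for the archimedean regulator, by \citet{Gar}; see also \citep{Ma}. Our integral divisors are modelled on those of \citet{KR}. Deducing modularity in codimension two from the case of divisors and $GL_2$-symmetry is the method of \citet{WZ} and \citet{YZZ1}, carried out on integral models over $\Q$ by \citet{HM}. The automatic convergence of such series is due to \citet{BR} over $\Q$ and was extended by \citet{Pol} and \citet{Rau}. We need a version without information at all the cusps, and we prove it by Pollack's method of combining reduction theory with a quantitative Sturm bound.

\subsection{Outline of the paper}
Section \ref{s:prelim} describes the intersection theory and the regulator on a product of totally degenerate curves. It then recalls the uniformization of Shimura curves, Shimura surfaces and special divisors.

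Section \ref{s:main} contains the proof of Theorem \ref{thm:shimura}. In Sections \ref{ss:local} and \ref{ss:global} we extend the special divisors to integral models and show that their generating series is modular. Sections \ref{ss:pairing} and \ref{ss:conv} construct the Siegel modular form. Section \ref{ss:jordan} restricts the asymptotic behaviour of its coefficients. Sections \ref{ss:periods} and \ref{ss:split} exhibit coefficients that violate this restriction.

The application to elliptic curves is given in Section \ref{s:ell}.

\subsection{Notation}
\begin{itemize}
\item For a totally real field $F$ of degree $d$, we write $\tr$ and $\Nm$ for the trace and norm to $\Q$. The relation $m\gg0$ means that $m$ is totally positive, and $m\geq0$ that $m\gg0$ or $m=0$. We write $\A$ for the adeles of $F$, and $\A^\Sigma$ for the finite adeles away from $\Sigma$.
\item A finite place $w$ is identified with its normalized valuation, extended to a completed algebraic closure $\C_w$ of $F_w$. The ring of integers of $F_w$ is $\cO_w$.
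\item We put $e(t)=e^{2\pi it}$ and let $\psi$ be the standard character of $F\backslash\A$. Schwartz spaces are denoted by $\cS(\cdot)$, and Weil representations attached to $\psi$ by $\omega$.
\item We write $[m,r,n]=\left(\begin{smallmatrix}m&r/2\\r/2&n\end{smallmatrix}\right)$ and $T[g]={}^tgTg$. For $g\in GL_2$, we put $\mm(g)=\mathrm{diag}(g,{}^tg^{-1})\in Sp_4$.
\item Divisors and cycles have rational or complex coefficients. Intersection theory over a Dedekind base is as in \citep[Chapter 20]{Ful}.
\end{itemize}

\section{Degenerate curves and Shimura surfaces}\label{s:prelim}

\subsection{Vertical divisors}\label{ss:vertical}
Let $X$ and $X'$ be smooth projective curves over $F_w$. Assume that they have regular semistable models $\cX$ and $\cX'$ whose geometric special fibres are unions of smooth rational curves, with dual graphs $\Gamma$ and $\Gamma'$. Let $\cW$ be the blow-up of $\cX\times\cX'$ at its singular points. It is regular. We describe its geometric special fibre in terms of $\Gamma\times\Gamma'$, as in \citep{SZ}; all intersection numbers are computed on this fibre.

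Each vertex $p$ of $\Gamma\times\Gamma'$ gives a component $Y_p$ of multiplicity one, which is a blow-up of $\mathbb P^1\times\mathbb P^1$. Each square $s=e\times e'$ gives an exceptional quadric $Y_s$ of multiplicity two. Cut each square into four triangles meeting at its centre $o_s$. A continuous function $G$ that is affine on these triangles defines a vertical divisor
\[
[G]=\sum_pG(p)Y_p+2\sum_sG(o_s)Y_s .
\]
If $p$ is a corner of $s$, the curve $C_{s,p}=Y_s\cap Y_p$ is a ruling of $Y_s$ and a $(-1)$-curve on $Y_p$. Therefore
\begin{equation}\label{eq:degree}
[G]\cdot C_{s,p}=G(p')+G(p'')-2G(o_s),
\end{equation}
where $p',p''$ are the corners adjacent to $p$. The degree of $[G]$ on a general fibre of either ruling of $Y_p$ is the graph Laplacian of $G$ at $p$ in the corresponding variable. In particular, if $[G]$ has degree zero on all these curves, then $G$ is locally constant.

A \emph{harmonic cochain} on a graph is an odd function on oriented edges whose sum over the edges leaving any vertex is zero. Let $c,c'$ be harmonic cochains on $\Gamma,\Gamma'$, with primitives $P,P'$ on the universal covers. Let $\theta$ be the function that is affine on triangles and equals $PP'$ at vertices and centres. A deck transformation changes $\theta$ by a linear combination of $1$, $P$ and $P'$, and the divisor of such a function has degree zero on every curve. So we can define
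\[
\alpha_{c\otimes c'}(C)=[\theta]\cdot\tilde C,
\]
where $\tilde C$ is any lift of the vertical curve $C$. This is a linear form on $CH_1$ of the special fibre. By linearity we obtain $\alpha_\beta$ for any tensor $\beta$ of harmonic cochains.

For a square $e\times e'$ with oriented sides, label the corners $00,10,01,11$ and put $\square_sG=G_{00}+G_{11}-G_{10}-G_{01}$.

\begin{lemma}\label{lem:triple}
If $\mathcal L$ is pulled back from $\cX\times\cX'$, then $\alpha_{c\otimes c'}([G]\cdot\mathcal L)=0$. Moreover,
\[
\alpha_{c\otimes c'}([G]\cdot[G])=-2\sum_{s=e\times e'}c(e)c'(e')\,G(o_s)\,\square_sG .
\]
\end{lemma}
\begin{proof}
Orient $e$ and $e'$ away from $p$. By \eqref{eq:degree}, $[\theta]\cdot C_{s,p}=-\frac12c(e)c'(e')$. By harmonicity, $[\theta]$ has degree zero on the general fibres of $Y_p$. Hence its restriction to $Y_p$ is $\frac12\sum_sc(e)c'(e')C_{s,p}$. Its restriction to $Y_s$ is $\frac12c(e)c'(e')(C_+-C_-)$, where $C_+$ and $C_-$ are the classes of $C_{s,00}$ and $C_{s,10}$. Put $a=G_{00}+G_{11}$, $b=G_{10}+G_{01}$ and $z=2G(o_s)$. Then
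\[
[\theta]\cdot[G]=\tfrac12\sum_sc(e)c'(e')\big((a+z)C_+-(b+z)C_-\big).
\]
These curves are contracted in $\cX\times\cX'$, which proves the first claim. For the second, note that $[G]\cdot C_+=b-z$ and $[G]\cdot C_-=a-z$, and that $(a+z)(b-z)-(b+z)(a-z)=2z(b-a)$.
\end{proof}

We will also describe divisors by their Green functions. Let $D$ be a $\Q$-Cartier divisor on a normal model and $z$ a $\C_w$-point. Then $g_D(z)$ denotes the valuation at $z$ of a local equation for $D$ at the specialization of $z$. The divisor is determined by the values of $g_D$ on any dense Zariski open set, and is effective if and only if $g_D\geq0$. Two effective divisors meet exactly when their Green functions are both positive at some point. On $\cW$ we have $g_{[G]}=G\circ\red$, where $\red$ is the retraction to $\Gamma\times\Gamma'$.

\subsection{Higher Chow groups and regulators}\label{ss:reg}
An element of $CH^2(X\times X',1)$ is represented by a sum $\xi=\sum_i(C_i,f_i)$. Here $C_i$ is a smooth projective curve mapping to $X\times X'$ and $f_i$ is a rational function on $C_i$, and the images of the $\dv(f_i)$ add up to zero. Taking the divisors on models of the $C_i$ instead gives a vertical $1$-cycle $\partial\xi$ on $\cW$, the \emph{boundary} of $\xi$. It is well defined in $CH_1$ of the special fibre, and every vertical divisor has degree zero on it. We set
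\[
r_\beta(\xi)=\alpha_\beta(\partial\xi).
\]

After a finite extension, choose semistable models of the $C_i$ that map to $\cW$ and on which the zeros and poles of $f_i$ specialize to smooth points. Let $\Gamma_i$ be their dual graphs, metrized using $w$. The function $w(f_i)$ and the slopes $\dot P,\dot P'$ are defined on $\Gamma_i$.

\begin{lemma}\label{lem:reg}
We have $r_{c\otimes c'}(\xi)=2\sum_i\int_{\Gamma_i}w(f_i)\,\dot P\,\dot P'$. In particular, the regulator is compatible with pushforward along a product of maps of curves. It is unchanged by finite extension of the base field, provided that the valuation and the functions $P,P'$ are kept fixed.
\end{lemma}
\begin{proof}
Let $\Delta$ be the Laplacian of a metrized graph. The degree of $[\theta]$ on a component is the sum of the outgoing slopes of $\theta$ at the corresponding vertex. Thus $r_{c\otimes c'}(\xi)=\sum_i\int w(f_i)\Delta\theta$. Write $\theta=PP'+\eta$; the function $\eta$ descends to $\Gamma\times\Gamma'$. The functions $P$ and $P'$ are harmonic on $\Gamma_i$, so $\Delta(PP')=2\dot P\dot P'$. Finally, $\int w(f_i)\Delta\eta=\int\eta\,\Delta w(f_i)=-\eta(\red\dv f_i)$, and these terms add up to zero.
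\end{proof}

\subsection{Shimura curves}\label{ss:curves}
Let $F$, $B$ and $\Sigma$ be as in Theorem \ref{thm:shimura}. Let $\cO\subset F$ be the semi-local ring of elements integral at $\Sigma$. Write $q$ for the reduced norm and $\langle x,y\rangle=q(x+y)-q(x)-q(y)$. Put
\[
\V=B\otimes_F\A^\Sigma,\qquad \GG=\V^\times\times\Z^\Sigma .
\]
Thus $\GG$ is the quotient of $B^\times(\A_f)$ by the units of the maximal orders at $\Sigma$. It acts on the tower of Shimura curves $X_U$ over $F$, for $U\subset\V^\times$ open and compact. The norm gives a map $q:\GG\to(\A^\Sigma)^\times\times\Z^\Sigma$.

For $w\in\Sigma$, let $B^w$ be the totally definite quaternion algebra ramified at the finite places $\Sigma-\{w\}$, and let $\Omega_w=\C_w-F_w$. For the real place $w=\infty$ where $B$ splits, let $B^w=B$, let $\C_w=\C$, and let $\Omega_w$ be the upper half plane. Fix isomorphisms $B^w\otimes\A^\Sigma\cong\V$ and $B^w\otimes F_w\cong M_2(F_w)$. The group $B^w_+$ of elements of totally positive norm embeds in $\GG$, where the map to $\Z^\Sigma$ records the valuations of the norm. There are $\GG$-equivariant uniformizations
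\begin{equation}\label{eq:CD}
X_U(\C_w)=B^w_+\backslash\Omega_w\times\GG/U .
\end{equation}
The geometric components are indexed by the norm modulo $F_+^\times q(U)$. For $w\in\Sigma$ this is the theorem of \v{C}erednik and Drinfeld \citep[\S5]{Var}. For neat $U$, it extends to a uniformization of a regular semistable model $\cX_U$ over $\cO$ by Drinfeld's formal model of $\Omega_w$, after an unramified base change. Frobenius acts on the dual graph through a translation of $\Z^\Sigma$. We write $\cW_U$ for the blow-up of $\cX_U\times\cX_U$ at its singular points.

For $w\in\Sigma$, let $\cC_w$ be the direct limit of the spaces $\cC_w^U$ of complex harmonic cochains invariant under $\Z^\Sigma$ and $(\A^\Sigma)^\times$. The oriented edges of the Bruhat--Tits tree form the set $GL_2(F_w)/F_w^\times I_w$, where $I_w$ is the standard Iwahori subgroup. So \eqref{eq:CD} identifies cochains with automorphic forms on $(B^w)^\times$, and
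\begin{equation}\label{eq:cochains}
\cC_w=\bigoplus_\pi\pi^{I_w}.
\end{equation}
Here $\pi$ runs over the automorphic representations with trivial central character that are Steinberg at $w$ and trivial at the places where $B^w$ ramifies. By strong multiplicity one, the summands are pairwise non-isomorphic irreducible representations of $\V^\times$.

\subsection{Special divisors}
Let $\HH\subset\GG^2$ and $H^w\subset(B^w_+)^2$ be the groups of pairs with equal norms. They act on $\V$ and on $B^w$ by $hx=h_1xh_2^{-1}$. Let $X=\varprojlim X_U$, and let $M\subset X\times X$ consist of the pairs lying in the same geometric component. For a neat open compact subgroup $K\subset\HH$, put $M_K=M/K$. For invertible $x$, let $D_x\subset\Omega_w^2$ be the curve $z_1=xz_2$.

\begin{lemma}\label{lem:unif}
For each $w\in\Sigma\cup\{\infty\}$ we have $M_K(\C_w)=H^w\backslash\Omega_w^2\times\HH/K$. For $0\ll m\in\cO$ and $\varphi\in\cS(\V)^K$, there is a divisor $Z(m,\varphi)$ on $M_K$ whose pullback to $\Omega_w^2\times\{h\}$, for each $w$ and $h$, is
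\begin{equation}\label{eq:Z}
\sum_{x\in B^w,\ q(x)=m}\varphi(h^{-1}x)D_x .
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal E$ be the closure of $\cO_F^\times$ in $\GG$. By \citep{Che} it is the profinite completion of $\cO_F^\times$. Hence an element of $\mathcal E$ whose square lies in $F^\times$ belongs to $\cO_F^\times$. We have $X(\C_w)=B_+^w\mathcal E\backslash\Omega_w\times\GG$, with components indexed by the norm modulo $F_+^\times\mathcal E^2$. So $\Omega_w^2\times\HH$ maps onto $M(\C_w)$. By the property of $\mathcal E$ just stated, the fibres are the orbits of the product of $H^w$ and the diagonal copy of $\mathcal E$. This copy lies in $H^wK$, which proves the first claim.

Let $(p_1,p_2)$ be the image of $(z,h)$, and let $b\in\GG$ have norm $m$. The same property shows that $p_2=p_1b$ if and only if $b=h_1^{-1}xh_2$ for some $x\in B^w$ with $q(x)=m$ and $z\in D_x$. Thus \eqref{eq:Z} is locally the sum of the graphs of the elements $b$ of norm $m$, with multiplicities $\varphi(b)$. This description does not involve $w$.
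\end{proof}

Taking $w=\infty$, we see that $M_K$ is the Shimura surface of $GSpin(B,q)$. The divisor $Z(m,\varphi)$ is the weighted special divisor of \citet{Kud} for the Schwartz function $\varphi\otimes1_\Sigma$, where $1_\Sigma$ is the characteristic function of the maximal orders at $\Sigma$.

For $K\subset U\times U$, let $\cM_K$ be the normalization of $\cW_U$ in $M_K$. By the lemma it is finite \'etale over $\cW_U$, and at $w\in\Sigma$ both are uniformized by the blow-up $\widehat\cW$ of the square of Drinfeld's formal model. Let $\mathcal K$ be the relative dualizing sheaf of $\cX_U$ and put
\[
\cD_0=-\tfrac12(pr_1^*\mathcal K+pr_2^*\mathcal K)\in\Pic(\cM_K)_\Q .
\]
Let $Z(0,\varphi)$ be the generic fibre of $\varphi(0)\cD_0$. We will use the following theorem of \citet[Theorem 1.3]{YZZ1} (see also \citep[Theorem 3.17]{YZZ2}): the series $\sum_{m\geq0}Z(m,\varphi)e(\tr m\tau)$ is a Hilbert modular form of parallel weight two with values in $\Pic(M_K)_\C$, and $SL_2(F)$ acts on it through the Weil representation on $\varphi\otimes1_\Sigma$.

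\section{Regulators and Siegel modular forms}\label{s:main}
In this section we prove Theorem \ref{thm:shimura}. Its hypothesis is first used in Section \ref{ss:pairing}.

\subsection{Divisors on $\widehat\cW$}\label{ss:local}
Fix $w\in\Sigma$. For $x=(x_{ij})\in M_2(F_w)$ and $z\in\Omega_w^2$, put
\[
s_x(z)=x_{11}z_2+x_{12}-z_1(x_{21}z_2+x_{22}),\qquad \sigma_x=s_x^2\,(dz_1dz_2)^{-1}.
\]
Then $\sigma_x$ is a meromorphic section of $2\cD_0$ on $\widehat\cW$, and $x\mapsto\sigma_x$ is equivariant under pairs of matrices with equal determinants. The Green function of $\frac12\dv\sigma_x$ is
\begin{equation}\label{eq:rho}
\rho_x(z)=w(s_x(z))-\tfrac12\big(\iota(z_1)+\iota(z_2)\big),\qquad \iota(z_j)=\max_{a\in F_w}w(z_j-a).
\end{equation}
We put $\rho_0=\infty$. Since $s_x$ is linear in $x$,
\begin{equation}\label{eq:ultra}
\rho_{y+tx}\geq\min(\rho_x,\rho_y)\qquad(t\in\cO_w).
\end{equation}

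The group $SL_2(F_w)^2$ is transitive on the squares of the product of trees. Over the standard square we have $t_j:=w(z_j)=\iota(z_j)\in[0,1]$ and
\begin{equation}\label{eq:linear}
w(az_j+b)=\min(w(az_j),w(b))\qquad(a,b\in F_w).
\end{equation}
Write $s_x=u_{00}+u_{10}+u_{01}+u_{11}$, where $u_{ij}$ is the term in $z_1^iz_2^j$. On the standard square define
\[
\mu_x=\min_{i,j}w(u_{ij})-\tfrac12(t_1+t_2).
\]
This is the minimum of $\rho_x$ on the fibres of $\red$, so it extends equivariantly to the product of trees. Each of the four functions in the minimum has the form $n\pm\frac12t_1\pm\frac12t_2$ with $n\in\Z\cup\{\infty\}$. Hence $\max(0,-\mu_x)$ is affine on triangles.

\begin{definition}
Let $N_x=[\max(0,-\mu_x)]$. For $x\neq0$ with $q(x)\in\cO_w$, let $\cD_x=\frac12\dv\sigma_x+N_x$.
\end{definition}

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item The divisor $\cD_x$ is effective, with Green function $\max(0,\rho_x)$.
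\item The class $\cD_x-\cD_0$ has degree zero on each vertical curve in the support of $\cD_x$.
\item If $\cD_x$ meets $\cD_y$, then $\langle x,y\rangle\in\cO_w$.
\item For each vertical curve $C$, the function $\varphi_C(x)=1_{\cO_w}(q(x))\,(\cD_0+N_x)\cdot C$ belongs to $\cS(M_2(F_w))$.
\end{enumerate}
\end{lemma}
\begin{proof}
We always have $\rho_x\geq\mu_x\circ\red$. For (1), we must show that equality holds where $\mu_x<0$. We work over the standard square. Suppose that $u_{11}$ has the smallest valuation at $z$; the other three cases are symmetric. We have
\[
u_{11}s_x=(u_{11}+u_{10})(u_{11}+u_{01})+(u_{11}u_{00}-u_{10}u_{01}),
\]
and the last bracket equals $q(x)z_1z_2$. By \eqref{eq:linear}, the first product has valuation $2w(u_{11})$, which is less than $t_1+t_2\leq w(q(x)z_1z_2)$. Hence $w(s_x)=w(u_{11})$.

By (1), the Green functions of $\cD_x$ and $N_x$ are never both positive, so these divisors are disjoint. As $\cD_x-\cD_0$ is the class of $N_x$, this gives (2).

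If $\cD_x$ meets $\cD_y$, there is a point where $\mu_x\geq0$ and $\mu_y\geq0$. At this point $w(q(x+y))\geq2\mu_{x+y}\geq0$, which gives (3).

On the finitely many squares relevant to $C$, the function $\max(0,-\mu_x)$ depends only on $x$ modulo a lattice. So $\varphi_C$ is locally constant. For $x$ outside a compact set, $\mu_x$ is negative on these squares. If also $q(x)\in\cO_w$, then $\cD_x$ is disjoint from $C$, and so $\varphi_C(x)=0$.
\end{proof}

\subsection{Divisors on $\cM_K$}\label{ss:global}
For $m\gg0$ in $\cO$, let $\cZ(m,\varphi)$ be the extension of $Z(m,\varphi)$ to $\cM_K$ obtained by replacing $D_x$ with $\cD_x$ in \eqref{eq:Z} for all $w\in\Sigma$. The sum is locally finite because $B^w$ is definite. It is invariant under translations of $\Z^\Sigma$, so it is defined over $\cO$. Put $\cZ(0,\varphi)=\varphi(0)\cD_0$. These classes are compatible with pullback as $K$ varies.

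\begin{proposition}\label{prop:divisors}
There is a non-zero ideal $\mathfrak n$, contained in the radical of $\cO$ and independent of $K$, with the following property. Let $\Delta\subset SL_2(\cO)$ be the principal congruence subgroup of level $\mathfrak n$. For every linear form $\lambda$ on $\Pic(\cM_K)_\C$ and every $\varphi\in\cS(\V)^K$, the series
\[
f(\varphi)=\sum_{m\in\cO,\ m\geq0}\lambda(\cZ(m,\varphi))\,e(\tr m\tau)
\]
converges, and $f(\omega(\gamma)\varphi)|_2\gamma=f(\varphi)$ for all $\gamma\in\Delta$.
\end{proposition}
\begin{proof}
Consider the curves $C_{s,p}$ and the general fibres of the $Y_p$ in $\widehat\cW$. Their classes form finitely many orbits under $SL_2(F_w)^2$, and this group commutes with the Weil representation. So we can choose $\mathfrak n$ such that $\Delta$ fixes all the corresponding functions $\varphi_C$, as well as the local factors of $1_\Sigma$.

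If $\lambda$ factors through $\Pic(M_K)_\C$, the statement is the theorem of Yuan, Zhang and Zhang. If $\lambda$ is the degree on the image of $C\times\{h\}$, then $f(\varphi)$ is the theta series of the definite space $B^w$ for the Schwartz function $\varphi(h^{-1}\cdot)\otimes\varphi_C\otimes1_{\Sigma-\{w\}}$. So the statement holds in this case too.

These two kinds of linear forms separate the points of $\Pic(\cM_K)_\C$. Indeed, a class killed by all of them is represented by a vertical divisor $[G]$ with $G$ locally constant, as in Section \ref{ss:vertical}. Such a divisor is pulled back from the semi-local Dedekind ring $H^0(\cM_K,\cO_{\cM_K})$, so it is principal. For fixed $\varphi$, the series attached to these linear forms lie in a finite dimensional space of modular forms. Hence the $\cZ(m,\varphi)$ span a finite dimensional space. On the sum of the spaces for $\varphi$ and $\omega(\gamma)\varphi$, every $\lambda$ is a linear combination of forms of the two kinds.
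\end{proof}

Let $m\gg0$, let $x_0\in\V$, and let $\Lambda\subset\V$ be an open compact subgroup. We call $\cZ(m,1_{x_0+\Lambda})$ \emph{small} if, for each $w\in\Sigma$ and each $h$, the divisors $\cD_x$ occurring in it are pairwise disjoint. This holds when $\Lambda$ is small enough in terms of $m$. Indeed, suppose that $\cD_x$ meets $\cD_{x'}$. Then $q(x-x')\in\cO\cap q(\Lambda)$ by Lemma \ref{lem:local}(3), and $q(x-x')$ lies between $0$ and $4m$ at each real place. For small $\Lambda$ this forces $x=x'$. Here and below, integrality at the places of $\Sigma-\{w\}$ is automatic, since $B^w$ ramifies there.

\begin{lemma}\label{lem:adjunction}
Let $\cZ$ be small and let $Y$ be a component of its support. Then $\cZ\cdot Y=\cD_0\cdot Y$ in $CH_1(Y)_\Q$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:local}(2), the class $\cZ-\cD_0$ has degree zero on all vertical curves in $Y$. This suffices if $Y$ is vertical, since its geometric components are rational surfaces.

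Suppose that $Y$ is horizontal. The generic fibre $Z$ of $\cZ$ is a smooth curve on which both projections are \'etale. So $\cD_0|_Z=-K_Z$, and the canonical class of $M_K$ restricts to $2K_Z$. By adjunction, the normal bundle of $Z$ is also $-K_Z$. Thus, on a resolution of $Y$, the class $\cZ-\cD_0$ is represented by a vertical divisor orthogonal to all vertical curves. By Zariski's lemma this is a combination of fibres, which are principal over a semi-local base.
\end{proof}

\subsection{A pairing on special divisors}\label{ss:pairing}
Let $\beta=(\beta_w)$ satisfy the hypothesis of Theorem \ref{thm:shimura}. Let $R$ be the space of $1$-cycles on $\cW_U$ spanned by the divisors of rational functions on two kinds of surfaces: components of the closed fibres, and components of the closures of Hecke correspondences. A vertical cycle in $R$ is the boundary of a special higher Chow cycle, up to rational equivalence in the fibres. So it is killed by $\sum_w\alpha_{\beta_w}$. We can therefore extend $\sum_w\alpha_{\beta_w}$ to a linear form $\ell$ on all $1$-cycles that vanishes on $R$. Fix such an extension.

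Fix a neat $K_0\subset\HH\cap(U\times U)$. For $K\subset K_0$, define $\ell$ on $1$-cycles of $\cM_K$ by pushing forward to $\cW_U$ and dividing by $d_K=\deg(M_K/M_{K_0})$. Call a divisor on $\cM_K$ \emph{special} if its generic fibre lies over Hecke correspondences. For special $D$ and any divisor class $D'$, the number
\[
(D,D')=\ell(D\cdot D')
\]
is well defined, and it does not change under pullback to a smaller $K$. If both divisors are special, it is symmetric, so it also depends only on the class of $D$.

The class $\cD_0$ is represented by a special divisor. Otherwise, Proposition \ref{prop:divisors} would give a non-zero constant modular form of weight two. Thus, for $m,n\geq0$ in $\cO$, we can define a distribution on $\V^2$ by
\[
b_{m,n}(\varphi_1\otimes\varphi_2)=(\cZ(m,\varphi_1),\cZ(n,\varphi_2)).
\]

\begin{lemma}\label{lem:min}
Let $\cZ_1,\cZ_2$ be small, with Green functions $g_1,g_2$. Let $\pi:\cM'\to\cM_K$ be a proper birational map from a normal scheme on which $\min(g_1,g_2)$ is the Green function of a $\Q$-Cartier divisor $D$. Then
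\[
(\cZ_1,\cZ_2)=2(\pi_*D,\cD_0)-\ell(\pi_*(D\cdot D)).
\]
In particular, $(\cZ_1,\cZ_2)$ depends only on $\min(g_1,g_2)$.
\end{lemma}
\begin{proof}
Such a map exists: take the normalized blow-up of $2\cZ_1\cap2\cZ_2$. The effective divisors $\pi^*\cZ_1-D$ and $\pi^*\cZ_2-D$ are disjoint. Expanding their product and pushing forward gives
\[
\cZ_1\cdot\cZ_2=(\cZ_1+\cZ_2)\cdot\pi_*D-\pi_*(D\cdot D),
\]
modulo rational equivalence on the support of $\cZ_1+\cZ_2$. Each component of $\pi_*D$ lies in both $\cZ_1$ and $\cZ_2$, so Lemma \ref{lem:adjunction} gives the formula. For the last claim, use the same $\cM'$ for two given pairs.
\end{proof}

Let $\mathcal P$ be the set of totally positive semidefinite matrices $[m,r,n]$ with $m,r,n\in\cO$. For $T\in\mathcal P$, let $\V_T\subset\V^2$ be the set of pairs $(x,y)$ with $[q(x),\langle x,y\rangle,q(y)]=T$.

\begin{proposition}\label{prop:invariance}
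There is a locally finite decomposition $b_{m,n}=\sum_{T=[m,r,n]\in\mathcal P}a(T,\cdot)$, where $a(T,\cdot)$ is a distribution supported on $\V_T$. For $g\in GL_2(\cO)$ and $\varphi\in\cS(\V^2)$,
\begin{equation}\label{eq:invariance}
a(T[g],\varphi)=a(T,\varphi(\cdot\,g)).
\end{equation}
\end{proposition}
\begin{proof}
If $m=0$ or $n=0$, the first claim is clear. In general, the set of $r$ with $[m,r,n]\in\mathcal P$ meets each compact subset of $\A^\Sigma$ in a finite set. Let
\[
\cZ_1=\cZ(m,1_{x_0+\Lambda_1}),\qquad\cZ_2=\cZ(n,1_{y_0+\Lambda_2}),
\]
with $\Lambda_1$ and $\Lambda_2$ sufficiently small. Suppose that a term $\cD_x$ of $\cZ_1$ meets a term $\cD_y$ of $\cZ_2$. Then $[m,\langle x,y\rangle,n]\in\mathcal P$ by Lemma \ref{lem:local}(3), and hence
\begin{equation}\label{eq:inner}
\langle x,y\rangle=\langle x_0,y_0\rangle .
\end{equation}
If no terms meet, then $\cZ_1$ and $\cZ_2$ are disjoint, because $\cM_K$ is proper. So $b_{m,n}$ is supported on the locally finite disjoint union of the $\V_T$. This gives the decomposition.

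The group $GL_2(\cO)$ is generated by diagonal matrices, the transposition, and the maps $(x,y)\mapsto(x,y+tx)$ with $t\in\cO$. For the first two types, \eqref{eq:invariance} follows from the equality $\cD_{\epsilon x}=\cD_x$ for $\epsilon\in\cO^\times$ and from the symmetry of the pairing.

For the third type, let $(x_0,y_0)\in\V_T$ with $T=[m,r,n]$. Take $\Lambda_1,\Lambda_2$ sufficiently small with $t\Lambda_1\subset\Lambda_2$, and put
\[
\cZ_3=\cZ(n+tr+t^2m,\,1_{y_0+tx_0+\Lambda_2}).
\]
It suffices to show that $(\cZ_1,\cZ_2)=(\cZ_1,\cZ_3)$. If $m=0$, then either $\cZ_1=0$, or $x_0\in\Lambda_1$ and $\cZ_3=\cZ_2$.

Assume that $m\gg0$. Each $\cZ_i$ is small, zero, or equal to $\cD_0$. Let $g_i$ be its Green function, where we set $g_i=\infty$ in the last case. Consider a point where $\min(g_1,g_2)>0$. There we have $g_1=\rho_x$ and $g_2=\rho_y$ for unique vectors $x$ and $y$ occurring in $\cZ_1$ and $\cZ_2$. By \eqref{eq:inner}, the vector $y+tx$ occurs in $\cZ_3$. Hence $g_3\geq\min(g_1,g_2)$ by \eqref{eq:ultra}. Exchanging the roles of $\cZ_2$ and $\cZ_3$, we conclude that
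\[
\min(g_1,g_2)=\min(g_1,g_3).
\]
If neither $\cZ_2$ nor $\cZ_3$ is $\cD_0$, we apply Lemma \ref{lem:min}. If both are, there is nothing to prove. If only $\cZ_2$ is $\cD_0$, say, then the support of $\cZ_1$ lies in that of $\cZ_3$, and we apply Lemma \ref{lem:adjunction}.
\end{proof}

\subsection{A Siegel modular form}\label{ss:conv}
For $\varphi\in\cS(\V^2)$, consider the formal series
\[
\Phi(Z,\varphi)=\sum_{T\in\mathcal P}a(T,\varphi)\,e(\tr\mathrm{Tr}(TZ)),
\]
where $Z$ lies in the product of $d$ Siegel half spaces of genus two. The sum is supported on a lattice. We know nothing about the size of $\ell$, so convergence has to be deduced from the symmetries. We begin with a Sturm bound that is uniform in the level. Write $c_n(f)$ for the Fourier coefficients of a Hilbert modular form $f$.

\begin{lemma}\label{lem:sturm}
Let $\Delta_0\subset SL_2(F)$ be a congruence subgroup. There is a constant $C$ with the following property. If $\mathcal F$ is a finite set of holomorphic forms of parallel weight two that is permuted by $\Delta_0$, then for all $f\in\mathcal F$ and all $n$,
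\[
|c_n(f)|\leq C(1+\tr n)^{2d}\max_{f'\in\mathcal F}\sum_{\tr n'\leq C}|c_{n'}(f')|.
\]
\end{lemma}
\begin{proof}
Let $\mathfrak S=\{\tau:\operatorname{Im}\tau_j\geq y_0\text{ for all }j\}$. Choose $y_0>0$ and finitely many $\delta\in SL_2(F)$, including $1$, such that the sets $\delta\mathfrak S$ meet every $\Delta_0$-orbit. Let $\|\mathcal F\|$ be the supremum on $\mathfrak S$ of the absolute values of the forms $f|_2\delta$. Their maximum over $f$ is periodic under a lattice depending only on $\Delta_0$. By the maximum principle, the supremum is therefore attained on a compact set independent of $\mathcal F$.

Moving $\tau$ into one of the sets $\delta\mathfrak S$ gives the usual estimate
\[
|f(\tau)|\ll\|\mathcal F\|\max\big(1,\Nm(\operatorname{Im}\tau)^{-2}\big).
\]
Hence $|c_n(f)|\ll\|\mathcal F\|(1+\tr n)^{2d}$. It remains to bound $\|\mathcal F\|$ by the initial coefficients.

If this is impossible, there are sets $\mathcal F_k$ of norm $1$ whose elements satisfy $\sum_{\tr n\leq k}|c_n|\leq1/k$. Choose $f_k\in\mathcal F_k$ attaining the norm. The part of its Fourier series with $\tr n>k$ is bounded by $2$ on $\mathfrak S$. By the maximum principle in the direction $\mathbf 1=(1,\dots,1)$, this part is bounded by $2e^{-2\pi k}$ on $\mathfrak S+i\mathbf 1$. So $f_k\to0$ on an open set. The $f_k$ are locally uniformly bounded, so they tend to zero on all compact sets by Montel's theorem. This contradicts $\|\mathcal F_k\|=1$.
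\end{proof}

\begin{proposition}\label{prop:siegel}
The series $\Phi(Z,\varphi)$ converges absolutely. Let $\Gamma_0(\mathfrak n)\subset Sp_4(\cO)$ consist of the matrices whose lower left block vanishes modulo $\mathfrak n$. Then
\begin{equation}\label{eq:siegel}
\Phi(\cdot,\omega(\gamma)\varphi)|_2\gamma=\Phi(\cdot,\varphi)\qquad\text{for all }\gamma\in\Gamma_0(\mathfrak n).
\end{equation}
\end{proposition}
\begin{proof}
Embed $SL_2$ in $Sp_4$ so that it acts on the second variable of $\V^2$. By Proposition \ref{prop:divisors}, the series $f_m(\varphi)=\sum_nb_{m,n}(\varphi)e(\tr n\tau)$ converges, and
\begin{equation}\label{eq:fm}
f_m(\omega(\gamma)\varphi)|_2\gamma=f_m(\varphi)\qquad(\gamma\in\Delta).
\end{equation}
This copy of $SL_2$ normalizes a Heisenberg subgroup $J$ of the Siegel parabolic $P$. The elements of $J$ act by
\[
\varphi(x,y)\mapsto\psi(\kappa q(x)+\mu\langle x,y\rangle)\,\varphi(x,y+\lambda x).
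\]

We first bound the coefficients. The stabilizer of $\varphi$ in $\Delta$ is a congruence subgroup that does not depend on $m$. It permutes the forms $f_m(\omega(\eta)\varphi)$ for $\eta\in J(\A^\Sigma)$, and its orbits are finite. So Lemma \ref{lem:sturm} applies to each orbit, with one constant.

Since $\cO$ is dense in $\A^\Sigma$, we may take $\lambda\in\cO$. By \eqref{eq:invariance}, the $n'$-th coefficient of $f_m(\omega(\eta)\varphi)$ is then a sum over $T'=[m,r',n']$ of terms of absolute value $|a(T'[u_\lambda],\varphi)|$, where $u_\lambda=\left(\begin{smallmatrix}1&\lambda\\0&1\end{smallmatrix}\right)$. In the non-zero terms, $r'$ lies in a translate of a fixed lattice, and so does $n'$ once $r'$ is given. Hence $O((1+\tr m)^d)$ terms have $\tr n'\leq C$, uniformly in $\lambda$. On the other hand, taking $\lambda=0$ and averaging over $\mu$ against a character isolates a single coefficient $a(T,\varphi)$. For $m\gg0$ we obtain
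\begin{equation}\label{eq:step}
|a([m,r,n],\varphi)|\ll_\varphi(1+\tr m+\tr n)^{3d}\sup_{T''}|a(T'',\varphi)|,
\end{equation}
where $T''$ has first entry $m$ and satisfies $\Nm\det T''\ll_\varphi\Nm(m)$.

Fix a finite set of Schwartz functions that is stable under $GL_2(\cO_F)$. As $\cO$ is a principal ideal domain, we can represent the cusps of $GL_2(\cO_F)$ by a finite set $\mathcal R\subset GL_2(\cO)$. A singular $T$ with a non-zero diagonal entry $m$ is carried by an element of $GL_2(\cO_F)\mathcal R$ to a matrix $[0,0,n]$ with $\Nm(n)\ll\Nm(m)$. Thus $a(T,\varphi)$ is the $n$-th coefficient of one of finitely many modular forms $f_0(\varphi')$. It is therefore bounded by a polynomial in $\Nm(m)$.

Let $A(D)$ be the maximum of $|a(T,\varphi)|$ over the chosen functions $\varphi$ and all non-singular $T$ with $\Nm\det T\leq D$. By reduction theory $A(D)$ is finite, and each such $T$ in the supporting lattice is carried by an element of $GL_2(\cO_F)\mathcal R$ to a matrix $[m,r,n]$ with $\tr m\ll D^{1/2d}$ and $\tr n\ll D$. We apply \eqref{eq:step} to this matrix and transform back using \eqref{eq:invariance}. This gives a constant $C$ such that
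\[
A(D)\leq CD^C\big(1+A(CD^{1/2})\big)\qquad(D\geq1).
\]
By induction, $A(D)\ll D^{2C+2}$. So the coefficients grow polynomially, and the series converges.

Now consider the group of all $\gamma\in Sp_4(\cO)$ that satisfy \eqref{eq:siegel} for every $\varphi$. It contains $P(\cO)$ by Proposition \ref{prop:invariance}. Let $\gamma\in\Delta$. By \eqref{eq:fm}, the two sides of \eqref{eq:siegel} agree on diagonal matrices $Z$, for every $\varphi$. Since $\gamma$ normalizes $J(\cO)\subset P(\cO)$, they also agree on all $J(\cO)$-translates of the diagonal. These translates are dense, so the group contains $\Delta$. Conjugating by $\mm(GL_2(\cO))$, we see that it contains the elements of level $\mathfrak n$ in the unipotent radical opposite to $P$. As $\mathfrak n$ lies in the radical of $\cO$, these elements and $P(\cO)$ generate $\Gamma_0(\mathfrak n)$.
\end{proof}

\subsection{Asymptotics of Fourier coefficients}\label{ss:jordan}
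Fix $v\in\Sigma$. Choose $\varpi\in\cO$ that is a uniformizer at $v$ and a unit at the other places of $\Sigma$. For $T\in\mathcal P$ and $\varphi\in\cS(\V^2)$, put
\[
a_k(T,\varphi)=a(\varpi^{2k}T,\varphi(\varpi^{-k}\,\cdot)).
\]

\begin{proposition}\label{prop:jordan}
If $a_k(T,\varphi)=ck$ for all large $k$, then $c=0$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:siegel} and strong approximation, $\Phi(\cdot,\varphi)$ defines a holomorphic automorphic form $\phi$ of parallel weight two on $Sp_4(\A)$. It is fixed by $\mm(GL_2(\cO_w))$ for $w\in\Sigma$. Let $W_T$ be its $T$-th Fourier coefficient, and write $\nu=|\cdot|_v$. Using invariance under $\mm(\varpi^k)\in Sp_4(F)$ and the product formula, we find
\begin{equation}\label{eq:whittaker}
W_T(\mm(\varpi^k)_v)=\nu(\varpi)^{4k}\,a_k(T,\varphi)\,e^{-2\pi\tr\mathrm{Tr}\,T}.
\end{equation}

Let $\Pi$ be the representation of $Sp_4(F_v)$ generated by $\phi$. Forming the germ at $k=\infty$ of the left side of \eqref{eq:whittaker} gives a linear map on $\Pi$. It factors through the Jacquet module along $P$, and carries the action of $\mm(\varpi)$ to the shift. The square root of the modulus character at $\mm(\varpi)$ is $\nu(\varpi)^3$.

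For an admissible representation $\Pi'$, consider the $GL_2(\cO_v)$-invariants of its normalized Jacquet module. Let $j(\Pi')$ be the generalized eigenspace of $\mm(\varpi)$ on this space with eigenvalue $\nu(\varpi)$. The functor $j$ is exact. If $c\neq0$, then $\mm(\varpi)$ is not a scalar on $j(\Pi)$. By Lemma \ref{lem:jacquet} below, it therefore suffices to embed $\Pi$ in a direct sum of irreducible representations and representations $(\chi\nu^{1/2}\circ\det)\rtimes1$ with $\chi$ unitary.

To a holomorphic form of weight two, we attach three objects equivariantly.
\begin{enumerate}
\item Its orthogonal projection to the cusp forms. These form a unitary representation.
\item The projection of its Klingen constant term to the cusp forms on $SL_2$. The factor $GL_1$ of the Levi subgroup acts on the constant term through $|\cdot|^2$ times characters of finite order, and $|\cdot|^2$ is the square root of the modulus character. So this projection lies in a sum of unitarily induced representations.
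\item Its Siegel constant term. This lies in a sum of unnormalized inductions of characters $\chi|\cdot|^2\circ\det$, with $\chi$ of finite order.
\end{enumerate}
If (2) and (3) vanish, then the Klingen constant term vanishes and the form is cuspidal. So the three maps are jointly injective. The targets of (1) and (2) are unitary and admissible, hence semisimple. The target of (3) has the second shape required above.
\end{proof}

\begin{lemma}\label{lem:jacquet}
We have $\dim j(\Pi')\leq1$ if $\Pi'$ is irreducible, or if $\Pi'=(\chi\nu^{1/2}\circ\det)\rtimes1$ with $\chi$ unitary.
\end{lemma}
\begin{proof}
We use the notation and the formulas for Jacquet modules in \citep{ST}. In the second case, the Jacquet module has a filtration with quotients
\[
\chi\nu^{1/2}\circ\det,\qquad\chi\times\chi^{-1}\nu^{-1},\qquad\chi^{-1}\nu^{-1/2}\circ\det .
\]
Their central characters have absolute values $\nu$, $\nu^{-1}$ and $\nu^{-1}$. So $\dim j(\Pi')\leq1$, with equality if $\chi$ is unramified and $\chi^2=1$.

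Let $\Pi'$ be irreducible with $j(\Pi')\neq0$. Then $\Pi'$ is a subquotient of an unramified principal series $I=\chi_1\times\chi_2\rtimes1$ with $\chi_1\chi_2=\nu$. The Jacquet module of $I$ has a filtration with the four quotients $\chi_1^{\pm1}\times\chi_2^{\pm1}$. Hence $\dim j(I)=1$ unless $\chi_1^2=1$ or $\chi_2^2=1$, and these cannot both hold. Suppose that $\chi_1^2=1$, so that $\dim j(I)=2$. Then $(\chi_1\nu^{1/2}\circ\det)\rtimes1$ is a subquotient of $I$ on which $j$ has dimension one. So the two dimensions belong to different composition factors.
\end{proof}

\subsection{Toric periods}\label{ss:periods}
The next lemma provides the cochains for which we will compute $a_k$. A cochain in $\cC_v$ is a function $c(e,g)$ of an oriented edge $e$ of the tree and an element $g\in\V^\times$.

\begin{lemma}\label{lem:periods}
Let $\pi$ and $\pi'$ occur in \eqref{eq:cochains} for $w=v$. There are a CM extension $L\subset B^v$ of $F$, split at $v$, and cochains $c\in\pi^{I_v}$ and $c'\in\pi'^{I_v}$ such that
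\[
c(e,t)\,c'(e,t)=1
\]
for all edges $e$ of the apartment of $L_v^\times$ and all $t\in(L\otimes\A^\Sigma)^\times$.
\end{lemma}
\begin{proof}
Choose a prime $l$ that splits completely in $F$, is unramified in the Hecke fields of $\pi$ and $\pi'$, and is prime to $\Sigma$ and to both conductors. Let $\mathfrak l$ be a place above $l$. Choose $L$ inert at $\Sigma-\{v\}$, and split at $v$, at $\mathfrak l$, and at the remaining primes of the conductors. Then $L$ embeds in $B^v$. We may assume that $L_v$ is diagonal in $M_2(F_v)$.

The base changes $\pi_L$ and $\pi'_L$ are cuspidal, because $\pi_v$ and $\pi'_v$ are Steinberg. They have root number $+1$, because $B^v$ ramifies at an even number of places. The Galois group of the ring class tower of $L$ of conductor $\mathfrak l^\infty$, modulo torsion, is isomorphic to $\Z_l$. In this situation, \citet[Theorem 1.4]{CV} prove that for every large $n$ this quotient has a character $\chi$ of conductor $\mathfrak l^n$ with $L(1/2,\pi_L\otimes\chi)\neq0$.

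At every place there is a non-zero local $\chi$-equivariant functional on $\pi$. Indeed, at each place either $L$ splits, or $\pi$ is an unramified principal series, or both $\pi$ and $\chi$ are trivial. By Waldspurger's formula \citep[Theorems 1.3 and 1.4]{YZZ2}, the period against $\chi$ over
\[
[L]=L^\times\A_f^\times\backslash(L\otimes\A_f)^\times
\]
is non-zero on $\pi$. At $v$ the local functional is Hecke's zeta integral against an unramified character, and this does not vanish on the new vector. So the period is non-zero on $\pi^{I_v}$.

For large $n$, the characters of conductor $\mathfrak l^n$ of our quotient are those of one fixed order. By the choice of $l$, they are all conjugate over the Hecke field. Periods are finite sums, so all these characters have non-zero periods on $\pi^{I_v}$. The same holds for $\pi'$.

Finally, restrict $\pi^{I_v}$ to the compact group $[L]$. We obtain a space of locally constant functions that is stable under the dense subgroup $(L\otimes\A^\Sigma)^\times$. It is therefore spanned by characters. So for $\chi$ of large conductor, we can choose $c$ restricting to $\chi$ and $c'$ restricting to $\chi^{-1}$. The claim follows, as $L_v^\times$ is transitive on the edges of its apartment up to orientation.
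\end{proof}

\subsection{Evaluating the coefficients at a split matrix}\label{ss:split}
Let $L$, $c$ and $c'$ be as in Lemma \ref{lem:periods}, with $L_v$ diagonal. Choose an $F$-basis $\bx=(x_1,x_2)$ of $L$ that is integral at $\Sigma$ and is an $\cO_v$-basis of the integral diagonal matrices. Let $T\in\mathcal P$ be its Gram matrix.

\begin{proposition}\label{prop:split}
Suppose that $\beta_v=c\otimes c'$. Then there are $\varphi\in\cS(\V^2)$ and a constant $N>0$ such that $a_k(T,\varphi)=2Nk$ for all $k\geq1$.
\end{proposition}
\begin{proof}
For $z\in\Omega_v^2$, let $t_j=v(z_j)$ and $\delta_j=\iota(z_j)-t_j$. These are the projection of $\red(z_j)$ to the apartment and its distance from the apartment. By \eqref{eq:ultra}, the function $\min(\rho_{x_1},\rho_{x_2})$ does not change if we replace $\bx$ by the two diagonal idempotents. For these, $s_x$ equals $z_2$ and $-z_1$. So \eqref{eq:rho} shows that the minimum of the Green functions of $\cD_{\varpi^kx_1}$ and $\cD_{\varpi^kx_2}$ is
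\[
G_{\bx}=\max\Big(0,\ k-\tfrac12\big(|t_1-t_2|+\delta_1+\delta_2\big)\Big).
\]
This function is affine on triangles.

Call a square \emph{central} for $\bx$ if it has the form $e\times e$ with $e$ in the apartment, both sides having the same orientation. On a central square, $G_\bx(o_s)=k$ and $\square_sG_\bx=1$. On any other square, the second entry of the maximum is affine, with slopes $\pm\frac12$ and a value in $\frac12\Z$ at the centre. So either $G_\bx(o_s)=0$, or $G_\bx$ is affine on $s$. Hence
\begin{equation}\label{eq:central}
G_\bx(o_s)\,\square_sG_\bx=\begin{cases}k&\text{if $s$ is central},\\0&\text{otherwise}.\end{cases}
\end{equation}

By Witt's theorem, every pair $\by\in(B^v)^2$ with Gram matrix $T$ is a translate of $\bx$ under $H^v$. We define $G_\by$ and the central squares of $\by$ by translation. For $\varphi\in\cS(\V^2)^K$, put
\[
N(\varphi)=\frac1{d_K}\sum_{(h,\by,s)}\varphi(h^{-1}\by)\,c(e,h_1)\,c'(e',h_2).
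\]
The sum runs over the $H^v$-orbits of triples, where $h\in\HH/K$, the pair $\by$ is as above, and $s=e\times e'$ is central for $\by$. It is finite. It is independent of $K$, since a change of level is a covering of square complexes.

We claim that $a_k(T,\varphi)=2kN(\varphi)$. Both sides are distributions supported on $\V_T$. So we may assume that $a_k(T,\varphi)=(\cZ_1,\cZ_2)$, where $\cZ_1$ and $\cZ_2$ are small and satisfy \eqref{eq:inner}. These divisors do not meet over any $w\neq v$ in $\Sigma$, because $T$ is isotropic at $v$ and $B^w$ is not. At $v$, the minimum of their Green functions is
\[
G=\sum_\by\varphi(h^{-1}\by)G_\by ,
\]
and the divisors $[G_\by]$ in this sum are pairwise disjoint. We can therefore apply Lemma \ref{lem:min} with $\cM'=\cM_K$ and $D=[G]$. The computation of Lemma \ref{lem:triple} applies equally to the covering $\cM_K$. Together with \eqref{eq:central}, it gives
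\[
(\cZ_1,\cZ_2)=-\frac1{d_K}\,\alpha_{c\otimes c'}([G]\cdot[G])=2kN(\varphi).
\]

The orbit $K_0\bx$ is open and compact in $\V_T$. Choose $\varphi$ whose restriction to $\V_T$ is its characteristic function. Each triple contributing to $N(\varphi)$ has a representative with $\by=\bx$. Modulo $K_0$ and $\Z^\Sigma$, the element $h$ then fixes $\bx$. So it has the form $(t,t)$ with $t\in(L\otimes\A^\Sigma)^\times$. By Lemma \ref{lem:periods}, every such triple contributes $1$. Thus $N(\varphi)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shimura}]
Let $\mathcal N\subset\bigoplus_w\cC_w\otimes\cC_w$ consist of the $\beta$ that satisfy the hypothesis at some level. Special cycles push forward to special cycles under change of level and under $\GG\times\GG$. By Lemma \ref{lem:reg}, it follows that $\mathcal N$ is a $\GG\times\GG$-submodule.

Suppose that its projection to $\cC_v\otimes\cC_v$ is non-zero for some $v$. By \eqref{eq:cochains}, this projection contains $\pi^{I_v}\otimes\pi'^{I_v}$ for some $\pi$ and $\pi'$. So there is $\beta\in\mathcal N$ with $\beta_v=c\otimes c'$, where $c$ and $c'$ are as in Lemma \ref{lem:periods}. For this $\beta$, Propositions \ref{prop:jordan} and \ref{prop:split} contradict each other.
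\end{proof}

\section{An application: Products of elliptic curves}\label{s:ell}
We now transfer Theorem \ref{thm:shimura} to $E\times E'$. The main point is to control the boundary at the places outside $\Sigma$.

\subsection{Integral classes}\label{ss:integrality}
We use the notion of integrality of \citet[\S1]{Sch1}. On a regular proper model, a class is integral at a place if and only if its boundary there vanishes. In general, integrality can be checked after any finite extension. So we may assume that each of the two curves has either good or split multiplicative reduction, and that in the second case the N\'eron polygon has at least three sides.

Suppose that both are Tate curves at $w$. The valuation on their Tate uniformizations gives functions $P$ and $P'$ as in Section \ref{ss:vertical}. We write $r_w$ for the resulting regulator. It has rational values. It changes sign if one of the two uniformizations is composed with $[-1]$, so it factors through the projection to $\cH$.

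\begin{lemma}\label{lem:integral}
Let $\xi\in\cH$.
\begin{enumerate}
\item If exactly one of the curves has good reduction at $w$, then $\xi$ is integral at $w$.
\item If both are Tate curves at $w$, then $\xi$ is integral at $w$ if and only if $r_w(\xi)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the product of the minimal regular models is regular. Say that $E$ has good reduction $E_w$. Since $E_w$ has finitely many rational points, $CH_1$ of the special fibre is spanned by the curves $E_w\times\{pt\}$ and $\{0\}\times\mathbb P^1$. These are fixed by $[-1]\times1$, so $\partial\xi=0$.

In (2), the special fibre of $\cW$ is a union of toric surfaces, described by a periodic triangulation of $\R^2$. Let $\lambda$ be a linear form on its $CH_1$. On each component, $\lambda$ is given by a toric divisor, that is, by a piecewise affine function on the star of a vertex, modulo affine functions. As $\R^2$ is simply connected, these glue to a function $G$ with $\lambda(C)=[G]\cdot\tilde C$.

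Translation by a period changes $G$ by an affine function. So $G$ is the sum of a quadratic polynomial and a periodic function. If $\lambda$ is odd under both involutions, we may take $G$ odd in each variable. Then $G$ is a multiple of $\theta$ plus a periodic function. The periodic function defines a vertical divisor on $\cW$, which has degree zero on $\partial\xi$. Hence $\lambda(\partial\xi)$ is a multiple of $r_w(\xi)$.
\end{proof}

\subsection{Construction of the classes}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We first reduce (2) to (1). Suppose that exactly one of the curves has potentially good reduction at $v$. Then the poles of $L_v(s)$ have real part $1/2$, and every class is integral at $v$ by Lemma \ref{lem:integral}.

Suppose instead that the curves are twists of Tate curves by characters $\eta$ and $\eta'$. Then $L_v(s)=L(s,\eta\eta')L(s-1,\eta\eta')$. This has a pole at $s=1$ exactly when $\eta=\eta'$, and the pole is simple. By Lemma \ref{lem:integral}, integrality at $v$ is the vanishing of a single regulator. The decomposition group acts on this regulator through $\eta\eta'$, so it vanishes on $\cH$ if $\eta\neq\eta'$. Thus (2) follows from (1).

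Now let $v$ be as in (1). At each place of $\overline F$ where both $j$-invariants are non-integral, Lemma \ref{lem:reg} defines a regulator, once the signs of the uniformizations are chosen. Since $\eta=\eta'$ at $v$, there is a non-zero Galois-invariant family $\mathbf r$ of rational values of these regulators that is supported above $v$. It is enough to find a class over some finite extension of $F$ that has regulators $\mathbf r$ and is integral at the places of good reduction. Indeed, by Lemma \ref{lem:integral}, the average of its Galois conjugates then has the required properties.

Suppose first that the curves are geometrically isogenous. Pass to an extension over which both are split semistable and an isogeny is defined. Take the graph of the isogeny together with a constant function $t$, and project to $\cH$. By Lemma \ref{lem:reg}, the regulator at $w$ is a non-zero multiple of $w(t)$. The boundary vanishes wherever $t$ is a unit. A rational multiple of such a class has the required properties, by finiteness of the class group.

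Assume from now on that the curves are not geometrically isogenous. We enlarge $F$ in three steps, keeping it totally real. First, we arrange that the reductions are as in Section \ref{ss:integrality} at all places. Second, we make both curves modular, by potential modularity for finitely many compatible systems \citep[Theorem 5.4.1]{BLGGT}. Let $\Sigma$ be the set of places where both curves are multiplicative. Third, we take a quadratic extension in which one place of $\Sigma$ is inert and the others split. Modularity is preserved by base change. Now $[F:\Q]$ is even and $|\Sigma|$ is odd, so there is an algebra $B$ as in Section \ref{ss:curves}.

By the Jacquet--Langlands correspondence and \citep[\S3.2]{YZZ2}, there are maps $f:X_U\to E$ and $f':X_U\to E'$ that are not locally constant. We can take $U$ maximal at all places where both curves have good reduction. Up to torsion, these maps are invariant under the centre. They are also invariant under $\Z^\Sigma$, because the reduction at $\Sigma$ is split multiplicative.

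For $w\in\Sigma$, lift $f$ to maps from $\Omega_w$ to the multiplicative group. The slopes of their valuations form a cochain $c_w\in\cC_w$. It is non-zero, since a bounded analytic function on $\Omega_w$ is constant. Define $c'_w$ in the same way. By Theorem \ref{thm:shimura}, applied at a neat level contained in $U$, the forms $r_{c_w\otimes c'_w}$ for $w\in\Sigma$ are linearly independent on special cycles. So some special cycle with rational coefficients has regulators $\mathbf r$. Push it forward by $f\times f'$, and let $\xi$ be the projection of the result to $\cH$. By Lemma \ref{lem:reg}, the class $\xi$ has regulators $\mathbf r$.

It remains to prove that $\xi$ is integral at a place $u$ where both curves have good reduction. The boundary lies in the part of $CH_1(E_u\times E'_u)_\Q$ that is odd in both variables. This part is $\mathrm{Hom}(E_u,E'_u)_\Q$, and a curve $(g,g'):Y\to E_u\times E'_u$ has class $g'_*g^*$ in it. So it suffices to show that this class vanishes for each component of the reduction of a Hecke correspondence.

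Absorb the part of the correspondence away from $u$ into $f'$. We are left with a Hecke correspondence at $u$, on a Shimura curve of neat level that is maximal at $u$. This curve has good reduction. By the congruence relation \citep[\S10]{Car}, each geometric component of the reduced correspondence is the graph of a power of Frobenius composed with a central Hecke operator, or the transpose of such a graph. Frobenius commutes with $f$ and $f'$. So the class of this component is a composite of a power of Frobenius, or of its dual, with the reduction of a homomorphism $E\to E'$ defined over $\overline F$. Every such homomorphism is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Q}]
The function $L(s)$ has a simple zero at $s=1$. By \citep[\S6]{Bei} and modularity, there is a class $\xi_\infty\in\cH$ whose regulator is a non-zero rational multiple of $L'(1)$, with respect to Beilinson's rational structure. This class is integral by \citep{Sch1,Sch2}.

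Let $S_0\subset S$ be the set of primes at which $L_p(s)$ has a pole at $s=1$. For $p\in S_0$, let $\xi_p$ be the class given by Theorem \ref{thm:main}(1). The $S$-regulator matrix of $\xi_\infty$ and the $\xi_p$ is triangular, and its determinant lies in $\Q^\times L'(1)\prod_{p\in S_0}\log p$.

For $p\in S_0$ we have $L_p(s)^{-1}=(1-p^{-s})(1-p^{1-s})$, while $L_p(1)\in\Q^\times$ for the other primes in $S$. So $L^S(s)$ vanishes to order $1+|S_0|$ at $s=1$, and its leading coefficient lies in the same coset.
\end{proof}

\begin{thebibliography}{99}
\bibitem[Barnet-Lamb et~al.(2014)]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor. Potential automorphy and change of weight. \emph{Ann. of Math.} 179, 2014.
\bibitem[Beilinson(1985)]{Bei} A.~A. Beilinson. Higher regulators and values of $L$-functions. \emph{J. Soviet Math.} 30, 1985.
\bibitem[Bruinier and Westerholt-Raum(2015)]{BR} J.~H. Bruinier and M.~Westerholt-Raum. Kudla's modularity conjecture and formal Fourier--Jacobi series. \emph{Forum Math. Pi} 3, 2015.
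\bibitem[Carayol(1986)]{Car} H.~Carayol. Sur la mauvaise r\'eduction des courbes de Shimura. \emph{Compositio Math.} 59, 1986.
\bibitem[Chevalley(1951)]{Che} C.~Chevalley. Deux th\'eor\`emes d'arithm\'etique. \emph{J. Math. Soc. Japan} 3, 1951.
\bibitem[Cornut and Vatsal(2007)]{CV} C.~Cornut and V.~Vatsal. Nontriviality of Rankin--Selberg $L$-functions and CM points. In \emph{$L$-functions and Galois representations}, London Math. Soc. Lecture Note Ser. 320, 2007.
\bibitem[Flach(1992)]{Fla} M.~Flach. A finiteness theorem for the symmetric square of an elliptic curve. \emph{Invent. Math.} 109, 1992.
\bibitem[Fulton(1998)]{Ful} W.~Fulton. \emph{Intersection theory}. Second edition, Springer, 1998.
\bibitem[Garcia(2016)]{Gar} L.~E. Garcia. Regularized theta lifts and $(1,1)$-currents on GSpin Shimura varieties. \emph{Algebra Number Theory} 10, 2016.
\bibitem[Howard and Madapusi(2022)]{HM} B.~Howard and K.~Madapusi. Kudla's modularity conjecture on integral models of orthogonal Shimura varieties. arXiv:2211.05108, 2022.
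\bibitem[Kudla(1997)]{Kud} S.~S. Kudla. Algebraic cycles on Shimura varieties of orthogonal type. \emph{Duke Math. J.} 86, 1997.
\bibitem[Kudla and Rapoport(2000)]{KR} S.~S. Kudla and M.~Rapoport. Height pairings on Shimura curves and $p$-adic uniformization. \emph{Invent. Math.} 142, 2000.
\bibitem[Ma(2026)]{Ma} S.~Ma. Borcherds products approximating Gersten complex. arXiv:2601.13643, 2026.
\bibitem[Mildenhall(1992)]{Mil} S.~J.~M. Mildenhall. Cycles in a product of elliptic curves, and a group analogous to the class group. \emph{Duke Math. J.} 67, 1992.
\bibitem[Pollack(2026)]{Pol} A.~Pollack. Automatic convergence for holomorphic modular forms. arXiv:2603.00838, 2026.
\bibitem[Ramakrishnan(1989)]{Ram} D.~Ramakrishnan. Regulators, algebraic cycles, and values of $L$-functions. \emph{Contemp. Math.} 83, 1989.
\bibitem[Raum(2026)]{Rau} M.~Raum. The geometric unitary Kudla conjecture. arXiv:2603.04282, 2026.
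\bibitem[Sally and Tadi\'c(1993)]{ST} P.~J. Sally and M.~Tadi\'c. Induced representations and classifications for $GSp(2,F)$ and $Sp(2,F)$. \emph{M\'em. Soc. Math. France} 52, 1993.
\bibitem[Scholl(2000)]{Sch1} A.~J. Scholl. Integral elements in $K$-theory and products of modular curves. In \emph{The arithmetic and geometry of algebraic cycles}, NATO Sci. Ser. C 548, 2000.
\bibitem[Scholl(2007)]{Sch2} A.~J. Scholl. Integral elements of $K$-theory and products of modular curves II. arXiv:0710.5453, 2007.
\bibitem[Spie{\ss}(1999)]{Spi} M.~Spie{\ss}. On indecomposable elements of $K_1$ of a product of elliptic curves. \emph{$K$-Theory} 17, 1999.
\bibitem[Sreekantan(2008)]{Sre} R.~Sreekantan. A non-Archimedean analogue of the Hodge-$\mathcal D$-conjecture for products of elliptic curves. \emph{J. Algebraic Geom.} 17, 2008.
\bibitem[Varshavsky(1998)]{Var} Y.~Varshavsky. $p$-adic uniformization of unitary Shimura varieties. II. \emph{J. Differential Geom.} 49, 1998.
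\bibitem[Yuan et~al.(2009)]{YZZ1} X.~Yuan, S.-W. Zhang and W.~Zhang. The Gross--Kohnen--Zagier theorem over totally real fields. \emph{Compositio Math.} 145, 2009.
\bibitem[Yuan et~al.(2013)]{YZZ2} X.~Yuan, S.-W. Zhang and W.~Zhang. \emph{The Gross--Zagier formula on Shimura curves}. Ann. of Math. Studies 184, 2013.
\bibitem[S.-W.~Zhang(2010)]{SZ} S.-W. Zhang. Gross--Schoen cycles and dualising sheaves. \emph{Invent. Math.} 179, 2010.
\bibitem[W.~Zhang(2009)]{WZ} W.~Zhang. \emph{Modularity of generating functions of special cycles on Shimura varieties}. Ph.D. thesis, Columbia University, 2009.
\end{thebibliography}
\end{document}
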